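\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\hK}{\widehat K}
\newcommand{\cH}{\mathcal H}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Chains of spheres in the liquid drop model]{Chains of spheres in the liquid drop model:\\ classification and Morse index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all axially symmetric critical points of small volume $V$ of
\[
\Per(\Omega)+\frac12\iint_{\Omega\times\Omega}\frac{dx\,dy}{|x-y|^\alpha},\qquad \Omega\subset\R^n,
\]
for every $n\ge3$ and $0<\alpha<n$, with no assumption on their topology or area. They are the ball and, for each $N\ge2$, one chain of $N$ almost round lobes joined by catenoidal necks. This chain has Morse index $2N-2$ and is nondegenerate up to rigid motions. In particular, the double sphere in the classical liquid drop model has index two and nullity five. We use the parity of the index to continue the chains up to the volume at which the ball loses stability.
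\end{abstract}

\maketitle

\section{Introduction}

In Gamow's liquid drop model, the energy of a nucleus is the sum of its surface area and its Coulomb self-energy. This is the case $n=3$, $\alpha=1$ of the functional
\[
\mathcal E(\Omega)=\Per(\Omega)+\frac12\iint_{\Omega\times\Omega}\frac{dx\,dy}{|x-y|^\alpha},
\qquad \Omega\subset\R^n,\quad 0<\alpha<n .
\]
An \emph{equilibrium} is a bounded open set with $C^2$ boundary, possibly disconnected, that is critical for $\mathcal E$ at fixed volume. Equivalently, its mean curvature $H$ satisfies
\begin{equation}\label{EL}
H(x)+\int_\Omega\frac{dy}{|x-y|^\alpha}=\lambda,\qquad x\in\partial\Omega,
\end{equation}
for some constant $\lambda$. Its \emph{Morse index} and \emph{nullity} are those of the second variation on all normal perturbations of mean zero.

For the classical model, Chodosh and Gianocca \cite{CG} have determined the minimizers at every volume. Much less is known about other equilibria. Frank \cite{F} constructed the branch that leaves the ball at $V=10$. Further bifurcations, also for general $n$ and $\alpha<n-1$, were found in \cite{DGM}, and necklaces of large volume in \cite{dPMZ}. Bohr and Wheeler \cite{BW} expected the first branch to end at two touching balls as $V\to0$; see \cite{XD} for numerical evidence.

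The work closest to ours is that of del Pino, Frank and Musso \cite{dPFM}. For $n=3$, $\alpha=1$ and small $V$, they construct by gluing an even, axially symmetric equilibrium made of two almost round lobes and a catenoidal neck of size $V^{4/3}$. They do not address its uniqueness. They announce, for a later paper, that its Morse index is two, and they expect its nullity to be five.

We extend their theorem to all dimensions and exponents, make it a classification, and compute the index and nullity of every solution. Let $B$ be the unit ball. For $l\ge1$ let
\[
f_l=\alpha\int_B\int_{B+2le_n}\frac{y_n-x_n}{|x-y|^{\alpha+2}}\,dy\,dx
\]
be the force between two unit balls whose centres are $2l$ apart.

\begin{theorem}[Classification]\label{T1}
Let $n\ge3$ and $0<\alpha<n$. There are $c_0,C_0>0$ with the following properties. Whenever $N\ge1$ and $0<V^{n+1-\alpha}\le c_0N$, there is a smooth, even, axially symmetric equilibrium $\Omega_{V,N}$ of volume $V$ with $N$ lobes and $N-1$ necks. It depends analytically on $V$, and $\Omega_{V,1}$ is a ball. Let $R=(V/(N|B|))^{1/n}$. Uniformly as $V^{n+1-\alpha}/N\to0$,
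\begin{enumerate}
\item each lobe, translated and rescaled by $1/R$, converges to the unit ball, smoothly away from the necks;
\item the $j$-th neck, rescaled by its radius $r_j$, converges in $C^\infty_{\rm loc}$ to the catenoid, and
\[
|S^{n-2}|\,r_j^{\,n-2}=(1+o(1))\,R^{2n-1-\alpha}\sum_{1\le i\le j<k\le N}f_{k-i}.
\]
\end{enumerate}
Conversely, every axially symmetric equilibrium of volume $V$ with $\Per(\Omega)\ge C_0V^{2-\alpha/n}$ is congruent to some $\Omega_{V,N}$.

In particular, there is $V_0>0$ such that for $V<V_0$ the axially symmetric equilibria of volume $V$ are, up to rigid motions, exactly $\Omega_{V,1},\Omega_{V,2},\Omega_{V,3},\dots$
\end{theorem}

\begin{theorem}[Morse index]\label{T2}
For $N\ge2$, the equilibrium $\Omega_{V,N}$ has Morse index $2N-2$ and nullity $2n-1$. Its unstable eigenfunctions are axially symmetric, and its kernel is generated by rigid motions.
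\end{theorem}

For $n=3$ and $\alpha=1$, the solution of \cite{dPFM} is therefore $\Omega_{V,2}$. It has index two and nullity five, and its neck radius is $(1+o(1))\frac V{12}(\frac{3V}{8\pi})^{1/3}$. Our proofs do not use the construction in \cite{dPFM}.

The ranges of $n$ and $\alpha$ cannot be enlarged. The energy is infinite for $\alpha\ge n$. For $n=2$, estimate \eqref{small} below gives $H>0$ when $V$ is small, so there are no necks.

Since all the indices are even, the theorems have a consequence beyond small volumes. Let $V_\star$ be the largest volume at which the ball is stable. It is computed in \cite{FFMMM} and equals $10$ in the classical model. Let $\mathcal S$ be the set of nonspherical equilibria that are symmetric about the $x_n$-axis and have barycentre $0$, with the $C^2$ topology.

\begin{theorem}[Continuation]\label{T3}
Let $N\ge2$, and let $\mathcal C$ be the connected component of $\mathcal S$ containing the sets $\Omega_{V,N}$.
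\begin{enumerate}
\item Each $\Omega\in\mathcal C$ is bounded by a sphere of revolution, every point of which is touched by an inscribed ball centred on the axis.
\item $\mathcal C$ contains equilibria of every volume in $(0,V_\star)$.
\item The only ball that can lie in the closure of $\mathcal C$ is the one of volume $V_\star$. If it does not, then $\mathcal C$ contains equilibria of every volume.
\end{enumerate}
\end{theorem}

This falls short of the prediction of Bohr and Wheeler. For $N=2$ we neither exclude the last alternative nor show that the even members of $\mathcal C$ form a single curve.

\medskip
The proofs meet three difficulties. The first is that translating the lobes along the axis costs almost no energy. We show that opening each neck by a suitable multiple of the gap produces a gain that dominates all nonlocal terms, uniformly in $N$.

The second is bending, against which a long chain is barely stable. Here we use an exact criterion, valid at every volume: bending is stable if and only if the centres of the tangent spheres move monotonically along the axis.

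The third is to obtain existence and uniqueness uniformly in $N$. Because every chain is nondegenerate, we can deform the kernel to $-|x|^2$ without changing the number of solutions. For that kernel the problem is an ordinary differential equation.

\medskip
Several of our tools are known. Force balancing goes back to \cite{KKS}; see \cite{AdPM,dPFM} for the liquid drop model. Chains of spheres with prescribed mean curvature were constructed by Butscher \cite{Bu}, and Ciraolo and Maggi \cite{CM} showed that boundaries of almost constant mean curvature and bounded area are close to unions of tangent spheres. The count of two unstable directions per lobe parallels the index growth of Delaunay ends \cite{BLR}. We also use Jacobi's ground state substitution and the rearrangement $f\mapsto\int|f'|$ familiar from one-dimensional spectral gap problems. The proof of Theorem \ref{T3} follows the degree arguments of Rabinowitz \cite{Ra} and White \cite{W}.

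\subsection{Scheme of the proof}
Section \ref{s2} shows that symmetric equilibria with a small potential are chains. Sections \ref{s3} and \ref{s4} study the second variation on symmetric and nonsymmetric perturbations. Section \ref{s5} treats the quadratic kernel. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{s6}, and Theorem \ref{T3} in Section \ref{s7}. The appendix contains the regularity facts that we use.

\subsection{Notation}
We write $x=(x',x_n)$, $\rho=|x'|$, $z=x_n$, $\hat x=x'/\rho$, and
\[
m=n-2,\qquad \omega=|S^m|,\qquad \ve=\min\{\tfrac12,n-\alpha\}.
\]
The boundary $\Sigma=\partial\Omega$ has outer normal $\nu$ and second fundamental form $A$. In Sections \ref{s2}--\ref{s4}, the constants in $\lesssim$ and $\asymp$ depend only on $n$ and $\alpha$.

We work with the radially decreasing kernels
\[
K(x)=\gamma|x|^{-\alpha}-\beta|x|^2,\qquad \gamma,\beta\ge0,\quad\gamma+\beta>0,
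\]
and set
\[
\hK(r)=\gamma r^{-\alpha}+\beta r^2,\qquad \eta_N(K)=\sum_{l=1}^N\hK(l),\qquad \phi=K*1_\Omega .
\]
A \emph{$K$-equilibrium} satisfies $H+\phi=\lambda$ on $\Sigma$. Dilation by $\mu$ replaces $K$ by $\mu^{-n-1}K(\cdot/\mu)$ and $\lambda$ by $\lambda/\mu$.

The second variation at a $K$-equilibrium is the form $Q=Q_0+\mathcal N$ on $H^1(\Sigma)$, where (see \cite[Section 6]{FFMMM})
\[
Q_0(u)=\int_\Sigma|\nabla u|^2-|A|^2u^2,\qquad
\mathcal N(u)=\frac12\iint_{\Sigma\times\Sigma}K(x-y)\Big[|\nu(x)-\nu(y)|^2u(x)^2-(u(x)-u(y))^2\Big].
\]
Normal components of rigid motions lie in its kernel. Subtracting $Q(\nu_k,tv)=0$, we find for Lipschitz functions $t$ and $v$ that
\begin{equation}\label{gs}
Q(t\nu_k,v)=\int_\Sigma\nabla t\cdot(\nu_k\nabla v-v\nabla\nu_k)
-\frac12\iint K(x-y)\,(t(x)-t(y))\big(\nu_k(y)v(x)-\nu_k(x)v(y)\big).
\end{equation}
For axially symmetric $\Sigma$, let $\cH_\ell\subset H^1(\Sigma)$ consist of the functions that are spherical harmonics of degree $\ell$ in $\hat x$. These spaces are mutually $Q$-orthogonal.

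\section{The geometry of the meridian}\label{s2}

\subsection{Meridians with small flux}
Parametrize the meridian by arclength $s$, so that
\[
\rho_s=-\sin\theta,\qquad z_s=\cos\theta,\qquad \nu=(\cos\theta\,\hat x,\sin\theta).
\]
The principal curvatures are $\theta_s$ and $\kappa=\cos\theta/\rho$, and $H=\theta_s+m\kappa$. Hence $(\rho^m\cos\theta)_s=H\rho^m\rho_s$, and Delaunay's flux
\begin{equation}\label{flux}
F=\rho^m\cos\theta-\rho^{m+1}\qquad\text{satisfies}\qquad F_s=(H-n+1)\rho^m\rho_s .
\end{equation}
Consider an arc on which $\rho$ is monotone. Let $a=\inf\rho$, let $\varsigma$ be the value of $\cos\theta$ at that end, and put $q=a/\rho$. Integration in $\rho$ gives
\begin{equation}\label{cos}
\cos\theta=\varsigma q^m+h\rho\,(1-q^{m+1}),
\end{equation}
where $h$ is an average of $H/(n-1)$. Since $1-q^{m+1}\le(1-q^m)(1+q)$,
\begin{equation}\label{sin}
\sin^2\theta\ge 1-|\cos\theta|\ge\tfrac13(1-q)\qquad\text{whenever }|h|(\rho+a)\le\tfrac23 .
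\end{equation}
In this range, the part of the arc where $\rho\le r$ has length at most $Cr$.

\begin{lemma}\label{Lode}
Suppose that $|H-n+1|\le\delta$ and $|F|\le\delta$ along a meridian curve, not necessarily embedded. For small $\delta$ the following hold, with $o(1)\to0$ as $\delta\to0$.
\begin{enumerate}
\item $\rho\le1+\delta$. Each critical point of $\rho$ is a nondegenerate maximum with $\rho=1+o(1)$, called an \emph{equator}, or a nondegenerate minimum with $\rho=o(1)$, called a \emph{waist}.
\item An arc on which $\rho$ is monotone has length at most $2$. If it joins a waist or the axis to an equator, it is $o(1)$-close to a quarter of a unit circle centred on the axis, traversed upwards. The closeness is $C^2$ on $\{\rho\ge r\}$ for each fixed $r>0$.
\item If $\cos\theta=-1$ at a waist, the arcs joining it to the two adjacent equators cross.
\end{enumerate}
\end{lemma}

\begin{proof}
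We have $\cos\theta=\rho+F\rho^{-m}$, which bounds $\rho$. At a critical point, $\rho^m|\pm1-\rho|\le\delta$ and $\rho_{ss}=m/\rho-H\cos\theta$. This proves (1).

On $\{\rho\ge r\}$ we have $\cos\theta=\rho+o(1)$ and $\theta_s=1+o(1)$. By \eqref{sin}, the rest of the arc has length at most $Cr$. This proves (2).

In (3), view the two arcs as graphs over $\rho$. Near the waist the later arc lies below the earlier one, because $z_s=-1$ there. At $\rho=\frac12$ it lies above, by (2).
\end{proof}

A \emph{$\delta$-chain} is a bounded, axially symmetric $C^2$ domain whose meridian is a single arc, with both ends on the axis, on which $|H-n+1|<\delta$ and $|F|<\delta$. We always take $\delta$ small. By embeddedness, $\cos\theta=1$ at every waist. So \eqref{cos} gives
\begin{equation}\label{curv}
\cos\theta\gtrsim\rho,\qquad |A|\lesssim\kappa\le1/\rho .
\end{equation}
In particular $z$ increases along the meridian. If there are $N$ equators, we denote the waists by $W_1,\dots,W_{N-1}$, their radii by $a_j$, and the horizontal discs that they bound by $D_j$. The waists cut $\Sigma$ into \emph{lobes} $\Sigma_1,\dots,\Sigma_N$.

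The length bound after \eqref{sin} gives $\int_{\Sigma_i}\rho^{\ve-2}\lesssim1$. The monotonicity formula gives $|\Sigma\cap B_r(x)|\lesssim r^{n-1}$ for $r\le1$. By continuous dependence for the equation $\theta_s=H-m\kappa$, the surface rescaled by $1/a_j$ about the centre of $D_j$ tends to the catenoid in $C^2_{\rm loc}$ as $\delta\to0$.

\begin{lemma}\label{Lnu}
There is $c_1>0$ with the following property. If $x,y$ lie on the boundary of a $\delta$-chain and $|x-y|\le c_1\rho(x)^2$, then the meridian arc between their heights has length $\lesssim|x-y|$, and $\rho\asymp\rho(x)$ on it. Moreover, for all $x,y\in\Sigma$,
\begin{equation}\label{Pi}
|\nu(x)-\nu(y)|\lesssim\min\Big\{1,\frac{|x-y|}{\rho(x)^2}\Big\},\qquad
\int_\Sigma\hK(|x-y|)\min\Big\{1,\frac{|x-y|}{\rho(x)^2}\Big\}\,dy\lesssim\eta_N(K)\,\rho(x)^{\ve-2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{curv}, $|d(\rho^2)/dz|\lesssim1$ and $|d\theta/dz|\lesssim1/\rho$. So $\rho\asymp\rho(x)$ on the arc, and $\theta$ varies there by at most $C|x-y|/\rho(x)$, which is small. This bounds the length. Together with $|\hat x-\hat y|\le2|x-y|/\rho(x)$, it also bounds $|\nu(x)-\nu(y)|$.

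In the integral, the region $|x-y|\ge1$ contributes $O(\eta_N(K))$. Elsewhere the integrand is at most $\hK(1)|x-y|^{1-\ve/2-\alpha}\rho(x)^{\ve-2}$. This is integrable because $\ve<2(n-\alpha)$.
\end{proof}

\subsection{The balancing identity}
Let a horizontal plane cut a $K$-equilibrium in a disc $D$, possibly empty, and let $\Omega^\pm$ be the parts above and below it. Integrate $(\lambda-\phi)\nu_n$ over $\partial\Omega^-$. The potential of $\Omega^-$ itself contributes zero, by translation invariance. Therefore
\begin{equation}\label{bal}
\omega\rho^m\cos\theta-\int_D(\lambda-\phi)=\mathcal F:=\int_{\Omega^-}\int_{\Omega^+}|\nabla K(x-y)|\,\frac{y_n-x_n}{|x-y|}\,dy\,dx ,
\end{equation}
where $\rho$ and $\theta$ are evaluated on $\partial D$. The integral converges since $\alpha<n$.

Now let the $K$-equilibrium be a $\delta$-chain with $N$ lobes, and let $\eta=\eta_N(K)$ be small. Summing over lobes gives
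\begin{equation}\label{phiF}
\sup_{\overline\Omega}|\phi|\lesssim\eta,\qquad \mathcal F\lesssim\eta\quad\text{for every horizontal plane}.
\end{equation}
At $W_j$ the left side of \eqref{bal} is $\omega a_j^m(1+O(a_j))$. The force between the $i$-th and $k$-th lobes is comparable to $\hK(k-i)/(k-i)$. Hence
\begin{equation}\label{aj}
a_j^m\asymp\sum_{i\le j<k}\frac{\hK(k-i)}{k-i}\ge\hK(1).
\end{equation}

\subsection{Equilibria with a small potential}

\begin{proposition}\label{Papriori}
Let $K=\gamma|x|^{-\alpha}$, and let $\Omega$ be an axially symmetric $K$-equilibrium with $\lambda=n-1$. If $\vartheta=\sup_{\R^n}\phi$ is small, then $\Omega$ is a $C\vartheta$-chain. Its number $N$ of lobes satisfies $\eta_N(K)\lesssim\vartheta$.
\end{proposition}

\begin{proof}
Each component of the meridian is an arc with ends on the axis or a closed curve.

\smallskip\noindent{\bf Step 1. Two kinds of components.}
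Suppose that $-\sqrt\vartheta\le F<0$ at some point. By \eqref{flux}, Lemma \ref{Lode} applies with $\delta=2\sqrt\vartheta$ within arclength $10$ of it. So the point lies on a monotone arc issuing from the axis or from a waist. At such a waist $\cos\theta=1$, by embeddedness. In both cases $F\ge0$ at that end of the arc. At the given point we then have $F\ge-C\vartheta$, and $\cos\theta>0$ by \eqref{cos}.

Thus $F$ never equals $-\sqrt\vartheta$. On a component where $F>-\sqrt\vartheta$, we have $\cos\theta>0$ and $\rho\le2$, so the component is an arc and a graph over $z$. A component where $F<-\sqrt\vartheta$ is closed. On it $\theta_s=H-m-mF\rho^{-m-1}\ge\frac12$, so it is convex and has length at most $4\pi$.

In both cases $\Omega$ lies on the bounded side of the corresponding surface. Hence no such surface encloses another, and $\Omega$ is the disjoint union of the solids that they bound.

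\smallskip\noindent{\bf Step 2. There are no closed components.}
On a closed component $\oint\cos\theta\,ds=\oint\theta_s\cos\theta\,ds=0$. Since $\theta_s\le n$ where $\cos\theta>0$, it follows that
\[
-\oint\phi\,dz=\oint H\cos\theta\,ds=m\oint\frac{\cos^2\theta}{\rho}\,ds\ge\frac c{\rho_{\max}} .
\]
So $\rho_{\max}\gtrsim1/\vartheta$, and $-\oint\phi\rho^{m+1}dz\ge(c-C\vartheta)\rho_{\max}^m$. The last quantity is at least a constant times the volume of the enclosed solid.

Let $\Omega'$ be the union of these solids. Fix a smooth field $X=\chi(\rho)(x',0)$ with $\chi=0$ for $\rho\le2$ and $\chi=1$ for $\rho\ge3$. We have shown that $\int_\Sigma\phi\,X\cdot\nu\le-c|\Omega'|$. On the other hand, the first variation of the Riesz energy gives
\[
\int_\Sigma\phi\,X\cdot\nu=\frac12\iint_{\Omega\times\Omega}\nabla K(x-y)\cdot(X(x)-X(y))+K(x-y)\big(\operatorname{div}X(x)+\operatorname{div}X(y)\big).
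\]
The integrand is $O(K(x-y))$ and vanishes unless $x$ or $y$ is in $\Omega'$. So the integral is $O(\vartheta|\Omega'|)$, and $\Omega'$ is empty.

\smallskip\noindent{\bf Step 3. The flux is small.}
The remaining solids occupy disjoint intervals of heights. A plane between two of them would violate \eqref{bal}, so there is only one. Its meridian starts with $F=0$. By Lemma \ref{Lode} it contains a ball of radius $\frac12$, and thus $\gamma\lesssim\vartheta$.

Fix a horizontal plane, and let $x_0$ be its point on the axis. Since $\rho\le2$, a point $y\in\Omega^+$ at height $t\ge1$ above the plane satisfies
\[
\int_{\Omega^-}|\nabla K(x-y)|\,dx\lesssim\gamma t^{-\alpha}\lesssim K(y-x_0).
\]
The points with $t\le1$ contribute $O(\gamma)$ to $\mathcal F$. Hence $\mathcal F\lesssim\vartheta$, and \eqref{bal} gives $|F|\lesssim\vartheta$. Finally, each lobe contains a ball of radius $\frac12$, so $\eta_N(K)\lesssim\sup\phi$.
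\end{proof}

\section{The linear problem for axially symmetric perturbations}\label{s3}

In this section $\Omega$ is a $K$-equilibrium and a $\delta$-chain with $N$ lobes. The numbers $\delta$ and $\eta=\eta_N(K)$ are small, independently of $N$. All functions belong to $\cH_0$, and we use the norm
\[
\|w\|_*^2=\int_\Sigma\rho^\ve\Big(|\nabla w|^2+\frac{w^2}{\rho^2}\Big).
\]

\subsection{The nonlocal term}

\begin{lemma}\label{LN}
We have $|\nabla H|\lesssim\eta\rho^{\ve-2}$ and $|\mathcal N(w)|\lesssim\eta\|w\|_*^2$.
\end{lemma}

\begin{proof}
The vector $\nabla H(x)=-\nabla_\Sigma\phi(x)$ is the tangential part of $\int_\Sigma K(x-y)(\nu(y)-\nu(x))\,dy$, as one sees by smoothing $K$. So \eqref{Pi} bounds $\nabla H$ and the first term of $\mathcal N$. It also bounds the part of the second term where $|x-y|\ge c_1\max\{\rho(x),\rho(y)\}^2$.

By symmetry, it remains to consider $|x-y|\le c_1\rho(x)^2$. Let $M$ be the Hardy--Littlewood maximal function of $\rho^{(m+\ve)/2}w_s$ in the variable $s$. Lemma \ref{Lnu} gives
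\[
|w(x)-w(y)|\lesssim|x-y|\,\rho(x)^{-(m+\ve)/2}M(x).
\]
The integral of $\hK(|x-y|)|x-y|^2$ over these $y$ is $O(\eta\rho(x)^2)$. So the remaining part is at most $C\eta\int M^2ds\lesssim\eta\|w\|_*^2$.
\end{proof}

\subsection{The linear problem on a lobe}

\begin{lemma}\label{Llobe}
If $w$ vanishes on all waists, then
\[
Q_0(w)\ge c\|w\|_*^2-C\sum_{i=1}^N\Big[\Big(\int_{\Sigma_i}w\Big)^2+\Big(\int_{\Sigma_i}w\nu_n\Big)^2\Big].
\]
\end{lemma}

\begin{proof}
We work on one lobe. For small $r$, split it into the zone $\{\rho\ge r\}$ and two caps $\{a\le\rho\le r\}$, where $a$ is a waist radius or zero. We choose first $r$ and then $\delta$.

On a cap let $\zeta=|\nu_n|-(\rho^\ve-a^\ve)$. Since $\rho^\ve-a^\ve\le\rho^\ve(1-a/\rho)$, estimate \eqref{sin} gives $\frac12|\nu_n|\le\zeta\le1$. We have the identities
\[
\Delta\nu_n+|A|^2\nu_n=\nabla H\cdot e_n,\qquad \Delta\rho=m/\rho-H\cos\theta .
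\]
With Lemma \ref{LN}, they give
\[
-\Delta\zeta-|A|^2\zeta\ge\Delta\rho^\ve-|\nabla H|\ge(\ve^2-Cr-C\eta)\rho^{\ve-2}.
\]
Also $|\operatorname{div}(\rho^\ve\nabla\zeta)|\lesssim\rho^{\ve-2}$ by \eqref{curv}. So there is $c>0$, independent of $r$, such that
\[
-\operatorname{div}\big((1-c\rho^\ve)\nabla\zeta\big)-|A|^2\zeta\ge c\rho^{\ve-2}\zeta .
\]
By density we may assume that $w$ vanishes near $\rho=a$; recall that a point has zero capacity. Multiply by $w^2/\zeta$, integrate by parts, and use $\nabla\zeta\cdot\nabla(w^2/\zeta)\le|\nabla w|^2$. At $\rho=r$ we have $|\zeta_s|/\zeta\lesssim r^{\ve-1}$. We obtain
\begin{equation}\label{cap}
\int_{\rm cap}|\nabla w|^2-|A|^2w^2\ge c\|w\|_{*,\rm cap}^2-Cr^{m-1+\ve}w(r)^2 .
\end{equation}

The zone is $C^2$-close to the corresponding zone of the unit sphere $S$. Transplant $w$ there and extend it by constants to $\tilde w\in H^1(S)$. The extension adds only negative terms to $Q_0$. So the spectral gap of $S$ yields
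\begin{equation}\label{zone}
\int_{\rm zone}|\nabla w|^2-|A|^2w^2\ge c\|\tilde w\|_{H^1}^2-C\Big(\int_S\tilde w\Big)^2-C\Big(\int_S\tilde wx_n\Big)^2 .
\end{equation}
Since $w(r)^2\lesssim r^{1-m}|\log r|\,\|\tilde w\|_{H^1}^2$, the boundary term in \eqref{cap} is absorbed. The two moments in \eqref{zone} differ from those of $w$ on the lobe by an arbitrarily small multiple of $\|\tilde w\|_{H^1}+\|w\|_{*,\rm caps}$. Finally $\|w\|_{*,\rm zone}\lesssim\|\tilde w\|_{H^1}$, uniformly in $r$, because $\ve>0$. Adding \eqref{cap} and \eqref{zone} proves the lemma.
\end{proof}

\subsection{Translating the lobes}
Let $t$ equal a constant $t_i$ on each $\Sigma_i$, and put
\[
\tau_j=t_{j+1}-t_j,\qquad T=\sum_ja_j^m\tau_j^2 .
\]
The function $t\nu_n$ is Lipschitz, since $\nu_n$ vanishes on the waists. Smoothing the jumps of $t$ in \eqref{gs} and passing to the limit, we get
\begin{equation}\label{Qt}
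Q(t\nu_n,v)=\sum_jk_j\tau_j\,v(W_j)+\int_\Sigma vg,\qquad
g(x)=\int_\Sigma K(x-y)(t(y)-t(x))\nu_n(y)\,dy,
\end{equation}
where $k_j=\omega a_j^m\,(m/a_j-H(W_j))\asymp a_j^{m-1}$.

\begin{lemma}\label{Lg}
We have $|\int_\Sigma vg|\lesssim T^{1/2}\|v\|_*$ and $|Q(t\nu_n)|\lesssim T$.
\end{lemma}

\begin{proof}
By \eqref{Qt},
\begin{equation}\label{Qtt}
Q(t\nu_n)=-\frac12\iint K(x-y)(t(x)-t(y))^2\nu_n(x)\nu_n(y).
\end{equation}
Use a cutoff to write $K=K_1+K_2$, with $K_1$ supported in $|x|\le\frac12$ and
\[
|D^pK_2(x)|\lesssim\hK(1+|x|)(1+|x|)^{-p},\qquad p=0,1,2 .
\]

Points $x,y$ of different lobes with $|x-y|\le\frac12$ lie on opposite sides of one neck. There $\nu_n$ has opposite signs, so $|\nu_n(y)|\le|\nu(x)-\nu(y)|$. By the proof of \eqref{Pi}, the contribution of $K_1$ to $g$ on $\Sigma_i$ is at most $C\hK(1)\rho^{\ve-2}(|\tau_{i-1}|+|\tau_i|)$, where $\tau_0=\tau_N=0$. In the same way, its contribution to \eqref{Qtt} is at most $C\hK(1)\sum\tau_j^2$. Both claims for $K_1$ follow from \eqref{aj} and $\int_{\Sigma_i}\rho^{\ve-2}\lesssim1$.

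For $K_2$, write $l_{ik}=1+|i-k|$ and
\[
U_i=\sum_k|t_k-t_i|\frac{\hK(l_{ik})}{l_{ik}}+\sum_j|\tau_j||D_j|\hK(l_{ij}).
\]
Since $(t_k-t_i)^2\le(k-i)\sum_{i\le j<k}\tau_j^2$ for $i<k$, estimate \eqref{aj} gives
\begin{equation}\label{sum}
\sum_{i,k}(t_k-t_i)^2\,\hK(l_{ik})\,l_{ik}^{-2}\lesssim T .
\end{equation}
By Cauchy--Schwarz and $|D_j|^2\lesssim a_j^m$, it follows that $\sum U_i^2\lesssim T$.

Regard $t$ as a step function of $x_n$. For $x\in\Sigma_i$, the divergence theorem turns the contribution of $K_2$ to $g(x)$ into
\[
\int_\Omega(t(y)-t_i)\,\partial_{y_n}K_2(x-y)\,dy+\sum_j\tau_j\int_{D_j}K_2(x-y)\,dy=O(U_i).
\]
This proves the first claim. In \eqref{Qtt} we apply the divergence theorem in both variables. The term where both derivatives fall on $K_2$ is bounded by \eqref{sum}. The terms where at least one falls on $t$ are bounded by $C\sum_j|\tau_j||D_j|(U_j+U_{j+1})\lesssim T$.
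\end{proof}

\subsection{The symmetric index}

\begin{proposition}\label{Pindex}
There are subspaces $X_\pm\subset\cH_0$ with the following properties.
\begin{enumerate}
\item $\dim X_-=2N-1$, and $Q(u)\le-c\|u\|_*^2$ on $X_-$.
\item $X_+$ has codimension at most $2N-1$ and consists of functions of mean zero. Moreover $Q(u)>0$ for $u\in X_+\setminus\R\nu_n$.
\end{enumerate}
Consequently, on the functions in $\cH_0$ of mean zero, $Q$ has index $2N-2$ and kernel $\R\nu_n$.
\end{proposition}

\begin{proof}
{\bf Step 1. The negative space.}
On the unit sphere, $Q_0$ is negative on a suitable cutoff of the constant function that vanishes near the poles. On the catenoid, the Jacobi field $x\cdot\nu$ is positive at the waist and negative on both ends, so $Q_0$ is negative on some symmetric function of compact support.

Transplant the first function to each lobe, and the second, at scale $a_j$, to each neck. These $2N-1$ functions have disjoint supports, and each satisfies $Q_0(u)\le-c\|u\|_*^2$. Lemma \ref{LN} gives (1).

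\smallskip\noindent{\bf Step 2. The positive space.}
Let $\chi_j$ be a fixed smooth bump, rescaled to arclength $a_j$ around $W_j$, with $\chi_j(W_j)=1$. Consider the functions
\[
u=t\nu_n+\psi+w,\qquad \psi=\sum_ja_j^{3/4}\tau_j\chi_j,\qquad w(W_j)=0,\qquad\int_{\Sigma_i}w\nu_n=0 .
\]
Every function vanishing on the waists is uniquely of the form $t\nu_n+w$. So these $u$ form a space of codimension $N-1$. We define $X_+$ by the $N$ further conditions
\[
\int_{\Sigma_j}w=-\tau_j\Big(|D_j|+a_j^{3/4}\int_\Sigma\chi_j\Big)\quad(j<N),\qquad\int_{\Sigma_N}w=0 .
\]
Since $\int_\Sigma t\nu_n=\sum\tau_j|D_j|$, these conditions imply $\int_\Sigma u=0$.

Lemma \ref{Llobe} gives $Q_0(w)\ge c\|w\|_*^2-CT$. By scaling, $|Q_0(\psi)|+\|\psi\|_*^2\lesssim T$. The function $\Delta\chi_j+|A|^2\chi_j$ is $O(a_j^{-2})$, on a set of area $O(a_j^{m+1})$ where $\rho\asymp a_j$. As $\ve\le\frac12$, this gives
\[
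|Q_0(\psi,w)|\lesssim\Big(\sum_ja_j^{m+\frac12-\ve}\tau_j^2\Big)^{1/2}\|w\|_*\le T^{1/2}\|w\|_* .
\]
Now expand $Q(u)=Q(t\nu_n)+2Q(t\nu_n,\psi+w)+Q(\psi+w)$. By \eqref{Qt} and Lemmas \ref{LN} and \ref{Lg},
\[
Q(u)\ge2\sum_jk_ja_j^{3/4}\tau_j^2+c\|w\|_*^2-CT\ge c\sum_ja_j^{m-\frac14}\tau_j^2+c\|w\|_*^2 ,
\]
since all $a_j$ are small. This proves (2).

\smallskip\noindent{\bf Step 3. The count.}
By (1), the index on functions of mean zero is at least $2N-2$. Among these functions $X_+$ has codimension at most $2N-2$. So by (2), the index and the nullity add up to at most $2N-1$. Finally, $\nu_n$ lies in the kernel.
\end{proof}

\section{The linear problem for nonsymmetric perturbations}\label{s4}

\subsection{Bending}
No smallness is assumed in this subsection. Let $\Omega$ be a nonspherical, axially symmetric $K$-equilibrium whose meridian is a single arc with $\kappa>0$, including at the poles. The normal line at a point $x(s)$ of the meridian meets the axis at height
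\[
\xi=z-\kappa^{-1}\sin\theta .
\]
For every constant $z_0$,
\begin{equation}\label{dist}
\frac d{ds}|x(s)-z_0e_n|^2=2\cos\theta\,(\xi(s)-z_0).
\end{equation}
In particular $\xi$ is not constant.

\begin{proposition}\label{Pbend}
The form $Q$ is nonnegative on $\cH_1$ if and only if $\xi$ is monotone. In that case its kernel in $\cH_1$ has dimension $2(n-1)$ and is generated by rigid motions.
\end{proposition}

\begin{proof}
The space $\cH_1$ is the sum of $n-1$ equivalent copies of $\{f(s)\nu_1\}$. By Hardy's inequality at the poles, $f\nu_1\in H^1$ if and only if $\int\rho^{m+2}f_s^2\,ds<\infty$. By \eqref{gs} and density,
\[
Q(f\nu_1)=\int p\,f_s^2\,ds-\iint_{s<s'}k(s,s')\,(f(s')-f(s))^2\,ds\,ds' .
\]
Here $p$ is a positive multiple of $\rho^m\cos^2\theta$, and $k(s,s')$ is the integral of $K(x-y)\nu_1(x)\nu_1(y)$ over the two parallels. Since $K(x-y)$ increases strictly with $\hat x\cdot\hat y$, we have $k>0$.

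Translation gives the null function $f=1$. Rotation gives $x_n\nu_1-x_1\nu_n=\xi\nu_1$, so $f=\xi$ is also a null function. Its equation reads
\begin{equation}\label{xieq}
p(r)\,\xi_s(r)=\iint_{s<r<s'}k(s,s')\,(\xi(s')-\xi(s))\,ds\,ds' .
\end{equation}
If $\xi$ is monotone, \eqref{xieq} shows that $\xi_s$ has no interior zero. By Cauchy--Schwarz,
\[
(f(s')-f(s))^2\le(\xi(s')-\xi(s))\int_s^{s'}\frac{f_s^2}{\xi_s}\,dr .
\]
Integrating against $k$ and using \eqref{xieq} gives $Q(f\nu_1)\ge0$.

Conversely, let $Q\ge0$ on $\cH_1$. Replacing $f$ by a primitive of $|f_s|$ lowers $Q$ strictly unless $f$ is monotone. So every null function is monotone, and in particular $\xi$ is. If $f$ is a null function, so is $f-c\,\xi$ for every $c$. Choose $c$ so that $\int p\,(f-c\,\xi)_s\,ds=0$. Then $f-c\,\xi$ is constant.
\end{proof}

We say that $\Omega$ is of \emph{canal type} if it is as above and $\xi$ is nondecreasing. In that case \eqref{dist} shows that the ball of centre $\xi(s)e_n$ and radius $1/\kappa(s)$ lies in $\Omega$ and touches $\Sigma$ at $x(s)$. Hence
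\begin{equation}\label{kap}
\kappa\ge(|B|/|\Omega|)^{1/n}.
\end{equation}

\begin{corollary}\label{Ccanal}
Among the pairs $(K,\Omega)$ in which $\Omega$ is a nonspherical, axially symmetric $K$-equilibrium, those of canal type form an open and closed set in the $C^2$ topology.
\end{corollary}

\begin{proof}
Closedness follows from \eqref{kap}. For openness, note that the eigenvalues of $Q$ on $\cH_1$ vary continuously and that the $2(n-1)$ rigid motions remain in the kernel. So $Q$ stays nonnegative on $\cH_1$, and $\xi$ stays monotone. The condition that $\xi$ is larger at the upper pole than at the lower one is open, as is $\kappa>0$.
\end{proof}

\subsection{Higher modes}

\begin{lemma}\label{Lhigh}
In the setting of Section \ref{s3}, suppose that $Q\ge0$ on $\cH_1$. Then $Q$ is positive definite on $\cH_\ell$ for all $\ell\ge2$.
\end{lemma}

\begin{proof}
Let $Y_\ell$ be a spherical harmonic on $S^m$ with mean square one and eigenvalue $\mu_\ell=\ell(\ell+m-1)$. Let $P_\ell$ be the zonal polynomial of degree $\ell$ with $P_\ell(1)=1$. Averaging over rotations gives, for $v=v(s)$,
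\[
Q(vY_\ell)-Q(vY_1)=(\mu_\ell-\mu_1)\int_\Sigma\frac{v^2}{\rho^2}+\iint K(x-y)\,v(x)v(y)\,(P_\ell-P_1)(\hat x\cdot\hat y).
\]
Since $|P_\ell'|\le\mu_\ell/m$ on $[-1,1]$,
\[
|(P_\ell-P_1)(\hat x\cdot\hat y)|\lesssim\mu_\ell|\hat x-\hat y|^2\lesssim\mu_\ell\,\rho(x)^{-2}\min\{1,|x-y|^2\}.
\]
By $2|v(x)v(y)|\le v(x)^2+v(y)^2$ and symmetry, the double integral is $O(\eta\mu_\ell\int v^2/\rho^2)$. We conclude because $\mu_\ell-\mu_1\ge\mu_\ell/2$.
\end{proof}

\section{Solving the problem for the quadratic kernel}\label{s5}

In this section $N$ is fixed, constants may depend on $N$, and $o(1)$ refers to $b\to0$.

\begin{proposition}\label{Pode}
For small $b>0$ there is exactly one $\delta$-chain with $N$ lobes that satisfies
\begin{equation}\label{ode}
H=n-1+b|x|^2
\end{equation}
and has its lower pole at a height $p\in I=[-N-\frac12,-N+\frac12]$. It is an $O(b)$-chain and a $K$-equilibrium for $K=-b|x|^2/|\Omega|$. For $N\ge2$ it is of canal type.
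\end{proposition}

\begin{proof}
{\bf Step 1. Existence.}
For $p\in I$, follow the regular solution of \eqref{ode} that leaves the axis at height $p$. It depends smoothly on $p$. On bounded intervals of arclength $F=O(b)$, so Lemma \ref{Lode} applies. The $i$-th lobe is close to the unit sphere centred at height $z_i=p+2i-1$. The function
\begin{equation}\label{G}
G=\rho^m\cos\theta-\frac{H\rho^{m+1}}{n-1}\qquad\text{satisfies}\qquad G_s=-\frac{2b}{n-1}(\rho\rho_s+zz_s)\rho^{m+1}.
\end{equation}
On the limiting sphere $\rho\rho_s+zz_s=z_iz_s$. So $G$ changes by $-c_nb(z_i+o(1))$ across the $i$-th lobe, with $c_n>0$. At the end of the $j$-th lobe,
\begin{equation}\label{Gj}
G=-c_nb\,\big(j(p+j)+o(1)\big).
\end{equation}
This is positive for $j<N$. So the curve passes through $N-1$ waists with $\cos\theta=1$, and it reaches its $N$-th equator at a point $(\rho_+(p),z_+(p))$.

The solution that ends on the axis at height $p'$ has its last equator at a point $(\rho_-(p'),z_-(p'))$, and $dz_-/dp'=1+o(1)$. These points form a smooth graph $\rho=\varrho(z)$. The chains that we seek correspond to the zeros of
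\[
M(p)=\rho_+(p)-\varrho(z_+(p)).
\]
At the common height $z_+(p)$, the values of $G$ on the forward and backward solutions differ by $-c_nb(N(p+N)+o(1))$. At an equator of given height, $G$ is a decreasing function of $\rho$ near $1$. So $M$ has the sign of $p+N$ at the endpoints of $I$, and it has a zero.

A closed solution satisfies $0=\int_\Sigma H\nu_n=2b\int_\Omega x_n$. Its barycentre is thus $0$, and it is an equilibrium for $K=-\beta|x|^2$ with $\beta=b/|\Omega|$.

\smallskip\noindent{\bf Step 2. The linearized equation.}
At a closed solution, the linearization of \eqref{ode} is $L=-\Delta-|A|^2-2b\,x\cdot\nu$. We have
\[
\langle Lu,u\rangle=Q(u)+\beta\iint|x-y|^2u(x)u(y),\qquad L\nu_n=-2bx_n .
\]
For $u\in\cH_0$ with $\int u=\int x_nu=0$, the double integral vanishes. So $L$ is positive definite on $\{u\in X_+:\int x_nu=0\}$, which has codimension at most $2N$.

For $w\in X_-$ and $t\in\R$,
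\[
\langle L(t\nu_n+w),t\nu_n+w\rangle\le-2b|\Omega|t^2+Cb|t|\|w\|_{L^2}-c\|w\|_{L^2}^2 ,
\]
which is negative definite for small $b$. So on $\cH_0$ the operator $L$ has exactly $2N$ negative eigenvalues and no kernel.

\smallskip\noindent{\bf Step 3. Uniqueness.}
Let $u$ and $v$ solve $Lu=\Lambda u$ and $Lv=\Lambda v$, where $u$ is regular and equal to $-1$ at the lower pole, and $v$ is regular and equal to $1$ at the upper pole. The Wronskian $\rho^m(uv_s-u_sv)$ is positive for very negative $\Lambda$. By Sturm--Liouville theory, its zeros in $\Lambda$ are the eigenvalues, and they are simple. By Step 2 it is positive at $\Lambda=0$.

For $\Lambda=0$, the functions $u$ and $v$ are the normal velocities of the two shooting families. Under a normal velocity $u$, an equator moves with velocity $(u,u_s/\theta_s)$ in the $(\rho,z)$-plane. Hence $v_s>0$ at the last equator, and
\[
M'(p)=\frac{uv_s-u_sv}{v_s}>0
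\]
at every zero of $M$. So there is only one zero, and it is $p=-N+o(1)$.

\smallskip\noindent{\bf Step 4. Canal type.}
Let $N\ge2$. Direct computation gives $\rho^m\cos^2\theta\,\xi_s=(n-1)G$ and $\rho\rho_s+zz_s=\xi z_s$. Below the first equator, \eqref{cos} gives $\kappa=1+o(1)$, so $\xi=1-N+o(1)<0$. Thus $G>0$ there by \eqref{G}. The same argument applies above the last equator.

Between these two equators, $G/b$ is uniformly close to a function that is monotone on each lobe and has the end values in \eqref{Gj} with $p=-N$. That function is bounded below by a positive constant there. Hence $\xi$ is increasing.
\end{proof}

\section{Continuation in the kernel}\label{s6}

Fix $\delta$ small enough for the previous sections. For $\eta_0>0$, let $\mathcal K_N$ be the convex set of kernels with $0<\eta_N(K)\le\eta_0$. Let $\mathcal M_N$ be the set of pairs $(K,\Omega)$ such that $K\in\mathcal K_N$ and $\Omega$ is a $K$-equilibrium and a $\delta$-chain with $N$ lobes, volume $N|B|$ and barycentre $0$.

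\subsection{Existence and uniqueness}

\begin{proposition}\label{Pcover}
If $\eta_0$ is small, independently of $N$, the projection $\mathcal M_N\to\mathcal K_N$ is a homeomorphism with analytic inverse. Moreover $\Omega$ is an $o(1)$-chain as $\eta_N(K)\to0$, uniformly in $N$.
\end{proposition}

\begin{proof}
{\bf Step 1. Improved bounds.}
Let $(K,\Omega)\in\mathcal M_N$ and $\eta=\eta_N(K)$. Dilate $\Omega$ by $\lambda/(n-1)=1+O(\delta+\eta)$. By \eqref{bal} and \eqref{phiF}, the result is a $C\eta$-chain. So it has volume $N|B|(1+o(1))$, and the dilation factor is $1+o(1)$. Hence $\Omega$ is an $o(1)$-chain. We choose $\eta_0$ so that it is always a $\delta/2$-chain.

\smallskip\noindent{\bf Step 2. The projection is a local homeomorphism.}
For symmetric normal graphs $f\in C^{2,\sigma}(\Sigma)$, with $\sigma$ as in the appendix, consider the system
\[
H+\phi=\lambda+\lambda'x_n,\qquad|\Omega_f|=N|B|,\qquad\int_{\Omega_f}x_n=0
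\]
in the unknowns $(f,\lambda,\lambda')$. Integration against $\nu_n$ shows that $\lambda'=0$ for every solution. By Lemma \ref{Lreg}, the system is analytic and its linearization is Fredholm of index zero.

For an element of the kernel, testing with $\nu_n$ shows that the variation of $\lambda'$ vanishes. Then $f\in\R\nu_n$ by Proposition \ref{Pindex}, and the barycentre condition gives $f=0$. So the analytic implicit function theorem applies.

\smallskip\noindent{\bf Step 3. The projection is proper.}
On a compact subset of $\mathcal K_N$, the radii $a_j$ are bounded below by \eqref{aj}. So the curvature is bounded by \eqref{cos}, and $H$ is bounded in $C^{0,\sigma}$. Schauder estimates give compactness in $C^2$. Limits are embedded by \eqref{curv}, and they belong to $\mathcal M_N$ by Step 1.

The projection is therefore a finite covering of a convex set. It remains to count its sheets.

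\smallskip\noindent{\bf Step 4. There is one sheet.}
Rescaling the chain of Proposition \ref{Pode} shows that $\mathcal M_N$ is not empty. On any sheet, take $\gamma=0$ and $\beta\to0$. Then $H$ equals a constant plus $\beta N|B||x|^2$. A dilation by a factor $\mu\to1$ turns $\Omega$ into a solution of \eqref{ode} with $b=\beta N|B|\mu^{-3}$ and with lower pole at height $-N+o(1)$.

The number $b$ depends continuously on $\beta$ and tends to $0$. So any two sheets produce a common small value of $b$. By Proposition \ref{Pode}, the two dilated sets coincide. Their volume determines $\mu$, and hence $\Omega$ and $\beta$. So the two sheets meet, and they are equal.
\end{proof}

\subsection{Completion of the proof of Theorems \ref{T1} and \ref{T2}}
Let $K=R^{n+1-\alpha}|x|^{-\alpha}$. Since $\sum_{l\le N}l^{-\alpha}\lesssim N^{1-\alpha/n}$,
\[
\eta_N(K)\lesssim(V^{n+1-\alpha}/N)^{1/n}.
\]
So $K\in\mathcal K_N$ if $c_0$ is small. We define $\Omega_{V,N}=R\,\Omega$, where $(K,\Omega)\in\mathcal M_N$. By uniqueness this set is even, and it is a ball if $N=1$.

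The convergence of the lobes and necks follows from Section \ref{s2} and Lemma \ref{Lreg}. The centres of the $i$-th and $k$-th lobes of $\Omega$ are $2(k-i)(1+o(1))$ apart. So the force between these lobes is $R^{n+1-\alpha}f_{k-i}(1+o(1))$, uniformly in $i<k$. Now \eqref{bal} gives the formula for $r_j=Ra_j$.

Conversely, let $\Omega$ be an axially symmetric equilibrium of volume $V$. Testing \eqref{EL} with $x\cdot\nu$ gives
\begin{equation}\label{poho}
n\lambda V=(n-1)\Per(\Omega)+\frac{2n-\alpha}2\int_\Omega\phi .
\end{equation}
By rearrangement, $\sup\phi\lesssim V^{1-\alpha/n}$. With the isoperimetric inequality, this yields
\begin{equation}\label{small}
\frac{\sup\phi}{\lambda}\lesssim\frac{V^{2-\alpha/n}}{\Per(\Omega)}\lesssim V^{(n+1-\alpha)/n}.
\end{equation}
Suppose that $\Per(\Omega)\ge C_0V^{2-\alpha/n}$ with $C_0$ large. After dilation by $\lambda/(n-1)$, Proposition \ref{Papriori} shows that $\Omega$ is a $C/C_0$-chain with some number $N$ of lobes. A translation and a further dilation close to $1$ place it in $\mathcal M_N$. Moreover $\Per(\Omega)\asymp N^{1/n}V^{1-1/n}$, so $V^{n+1-\alpha}/N\lesssim C_0^{-n}$, which is below $c_0$ for large $C_0$. Thus $\Omega$ is congruent to $\Omega_{V,N}$. For small $V$ the hypothesis on the perimeter is automatic by \eqref{small}. This proves Theorem \ref{T1}.

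Now let $N\ge2$. The set $\mathcal M_N$ is connected, and by Proposition \ref{Pode} it has a member of canal type. By Corollary \ref{Ccanal}, all its members are of canal type. So $Q$ is nonnegative on $\cH_1$ with nullity $2n-2$, by Proposition \ref{Pbend}. It is positive definite on $\cH_\ell$ for $\ell\ge2$, by Lemma \ref{Lhigh}. On the functions of mean zero in $\cH_0$ it has index $2N-2$ and nullity one, by Proposition \ref{Pindex}. This proves Theorem \ref{T2}. \qed

\section{Continuation in the volume}\label{s7}

In this section $K=|x|^{-\alpha}$.

\begin{lemma}\label{Lcomp}
Consider a sequence in $\mathcal S$ of canal type, with bounded perimeters and with volumes in a compact subset of $(0,\infty)$. A subsequence converges in $C^2$ to a member of $\mathcal S$ or to the ball of volume $V_\star$.
\end{lemma}

\begin{proof}
By \eqref{poho}, $\lambda$ and $H$ are bounded. By \eqref{sin}, there is $r_0>0$ with the following property. From each pole, and on both sides of each critical point of $\rho$ with value $a<r_0$, the radius increases to $r_0$ within bounded length.

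If $a<r_0/2$, then \eqref{kap} bounds $z_s$ from below where $r_0/2\le\rho\le r_0$. So $\Omega$ contains a cylinder of fixed size on each side of the waist, at bounded distance. Hence $\mathcal F\ge c$ there, and \eqref{bal} gives $a\ge c$.

Thus $\rho\ge c$ outside the two polar arcs. On the polar arcs $\kappa$ is bounded by \eqref{cos}. So the curvature and the length of the meridian are bounded, and Schauder estimates give a convergent subsequence. The limit is embedded by \eqref{kap}.

Suppose that the limit is a ball, of volume $V$. On spherical harmonics of $S^{n-1}$ of degree $k\ge2$, its second variation is a positive multiple of $1-d_kV^{(n+1-\alpha)/n}$, for some constants $d_k$. Every degree occurs in $\cH_1$, so all these numbers are nonnegative. One of them vanishes, since otherwise the implicit function theorem would force nearby equilibria to be balls. Hence $V=V_\star$.
\end{proof}

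\begin{proof}[Proof of Theorem \ref{T3}]
By Corollary \ref{Ccanal}, all members of $\mathcal C$ are of canal type. This gives (1), and Lemma \ref{Lcomp} gives the first part of (3).

Fix $V_2>0$. Let $Z$ be the component of $\{\Omega\in\mathcal S:|\Omega|\le V_2\}$ that contains $\Omega_{V,N}$ for small $V$. The remaining claims follow if we show that $Z$ reaches the volume $V_2$ or has the ball of volume $V_\star$ in its closure. Suppose that it does neither.

\smallskip\noindent{\bf Step 1. Compactness.}
If $c_0N'\ge V_2^{n+1-\alpha}$, the curve $V\mapsto\Omega_{V,N'}$ reaches $V_2$, so it does not meet $Z$. By Theorem \ref{T1}, the perimeter is therefore bounded on $Z$. Fix $0<V_1<\min\{V_0,V_2\}$. By Lemma \ref{Lcomp}, the set $Z_1=Z\cap\{|\Omega|\ge V_1\}$ is compact.

By Lemma \ref{Lreg} and a Lyapunov--Schmidt reduction, $\mathcal S$ is locally a finite-dimensional analytic set. So it is locally connected, and $Z$ is open in $\mathcal S$.

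From now on we regard equilibria as critical points among symmetric sets with given volume and barycentre $0$. The members of $Z_1$ of volume $V_1$ form a finite, nonempty set of chains. By Proposition \ref{Pindex}, they are nondegenerate and have even index.

\smallskip\noindent{\bf Step 2. A generic perturbation.}
Add $\int_\Omega P$ to the energy, where $P$ is a polynomial in $\rho^2$ and $z$. Since $Z_1$ is compact, we can choose a finite-dimensional space of such polynomials to which no nonzero null function at a point of $Z_1$ is orthogonal. The solutions $(P,\Omega)$ near $\{0\}\times Z_1$ then form a finite-dimensional manifold.

By Sard's theorem, there are arbitrarily small $P$ for which the solutions near $Z_1$ with $|\Omega|\ge V_1$ form a compact regular curve. Its boundary points are the perturbations of the chains of volume $V_1$. So some arc of this curve joins two boundary points. The derivative $\dot V$ of the volume is positive at its start and negative at its end.

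\smallskip\noindent{\bf Step 3. Parity.}
Near each of its points, a Lyapunov--Schmidt reduction represents the arc as the regular zero set of $\nabla_ye(V,y)$, where $e$ is analytic on an open subset of $\R\times\R^k$. The Morse index differs from that of $D_y^2e$ by a constant. By Cramer's rule, $\dot V$ equals $\det D_y^2e$ times a continuous function without zeros. By analyticity, $\dot V$ has isolated zeros.

So the sign of $(-1)^{\rm index}\dot V$ is the same at all nondegenerate points of the arc. At its two ends the indices are even and the signs of $\dot V$ are opposite, a contradiction.
\end{proof}

\section{Appendix: Regularity of the potential}

Fix $0<\sigma<\min\{1,n-\alpha\}$.

\begin{lemma}\label{Lreg}
\begin{enumerate}
\item Let $\Sigma$ be smooth. For small $f\in C^1(\Sigma)$, let $\phi_f(x)$ be the potential of the domain bounded by the normal graph of $f$, evaluated at $x+f(x)\nu(x)$. Then $(\gamma,\beta,f)\mapsto\phi_f$ is analytic with values in $C^{0,\sigma}(\Sigma)$.
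\item Every $K$-equilibrium is smooth. If equilibria converge in $C^2_{\rm loc}$ while $\lambda$, $\gamma$, $\beta$ and $\sup_\Omega\hK*1_\Omega$ stay bounded, then they converge in $C^\infty_{\rm loc}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $x+f\nu$ to a $C^1$ diffeomorphism $\Phi$ that depends affinely on $f$. Then
\begin{equation}\label{pull}
\phi_f(x)=\int_\Omega K(\Phi(x)-\Phi(y))\det D\Phi(y)\,dy .
\end{equation}
The quadratic part of $K$ gives a polynomial in $f$. For the other part, write
\[
|\Phi(x)-\Phi(y)|^{-\alpha}=|x-y|^{-\alpha}(1+q(x,y))^{-\alpha/2}.
\]
Here $q$ is a polynomial in $f$, and $|q|+|x-y||\nabla_xq|\le C\|f\|_{C^1}$. So the binomial series converges in the space of kernels $k$ with norm $\sup|x-y|^\alpha(|k|+|x-y||\nabla_xk|)$. Such kernels map $L^\infty(\Omega)$ boundedly into $C^{0,\sigma}$. This proves (1).

For (2), note that $\phi\in C^{0,\sigma}$, so $\Sigma\in C^{2,\sigma}$ by Schauder theory. Suppose that $\Sigma\in C^{k,\sigma}$ near a point. Use a cutoff to separate the distant part of $\Omega$. Each derivative of its potential is bounded by a multiple of $\hK*1_\Omega$.

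Write the near part as in \eqref{pull}, with a half-space in place of $\Omega$ and a flattening map $\Phi\in C^{k,\sigma}$. Substitute $y=x+y'$. Tangential derivatives in $x$ of the integrand up to order $k-1$, and their H\"older quotients, are $O(|y'|^{-\alpha})$. So $\phi|_\Sigma\in C^{k-1,\sigma}$, and $\Sigma\in C^{k+1,\sigma}$. The bounds are locally uniform, and (2) follows by induction.
\end{proof}

\end{document}
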